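# Branching bisimilarity of Basic Parallel Processes is decidable and Ackermann-complete

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that branching bisimilarity is decidable for all Basic Parallel Processes (BPP). Decidability was previously known for normed processes. We also determine the complexity: the problem is Ackermann-complete, and it is hard already in the normed case. The upper bound uses the approximation method of Hofman and Totzke, with new approximants that converge at level ω at an explicit rate. We further show that weak bisimilarity of BPP is Ackermann-hard, and that neither equivalence is effectively semilinear.

## 1. Introduction

Basic Parallel Processes are the transition systems of commutative context-free grammars, or equivalently of communication-free Petri nets.

### Previous results

Strong bisimilarity of BPP is decidable (Christensen, Hirshfeld and Moller [2]) and PSPACE-complete (Srba [17], Jančar [9]). Less is known for the two standard equivalences that abstract from silent steps: branching bisimilarity [7] and weak bisimilarity. For these, a single step can have infinitely many candidate responses.

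Czerwiński, Hofman and Lasota [3] proved branching bisimilarity decidable for *normed* BPP, in which every variable can terminate. Yin, Fu, He, Huang and Tao [22] showed that it is undecidable for the models above BPP in the process rewrite hierarchy, even in the normed case. This left open the case of unrestricted BPP. Weak bisimilarity is known to be decidable for some subclasses [8, 18]. To my knowledge, the best previous lower bound for either equivalence on BPP is PSPACE-hardness [17].

Both equivalences are congruences on ℕ^d. They are therefore semilinear [4], that is, definable in Presburger arithmetic.

### New results

Let Ack be the Ackermann function. The class ACKERMANN consists of the problems decidable in time Ack(p(n)) for some primitive recursive p. Hardness refers to primitive recursive reductions [15].

**Theorem A.** Branching bisimilarity of arbitrary BPP is decidable and belongs to ACKERMANN. For each fixed number of variables it is primitive recursive.

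**Theorem B.** Branching bisimilarity and weak bisimilarity are both ACKERMANN-hard, even for normed BPP. Hence branching bisimilarity is ACKERMANN-complete, both for BPP and for normed BPP.

**Theorem C.** No algorithm computes, from a normed BPP, a Presburger formula defining its branching bisimilarity. The same holds for weak bisimilarity.

We do not settle the decidability of weak bisimilarity.

### Method and credits

Hofman and Totzke [8] study weak bisimilarity by changing the rules of the bisimulation game. Their aim is to obtain approximants that are decidable at every finite level and converge at level ω. Their tools are congruence, Presburger definability and Dickson's lemma. They show that several natural approximants fail to converge at ω, and they remark that the method gives no complexity bounds.

We carry out this programme for branching bisimilarity, with two changes to the game.

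1. **Duplicator may use only short responses.** The idea of bounding responses is due to [3], where a linear bound is proved for normed systems. Our main technical result, Theorem 4, gives a bound for all systems.
2. **Spoiler may attack pairs in the congruence generated by the pairs seen so far.** This yields a rate of convergence, and hence a complexity bound.

The termination argument is the leading-term argument from Gröbner basis theory; compare [2, 19] for strong bisimilarity. Jančar and Schmitz [10] used length-function theorems to bound a bisimilarity algorithm for a different model. Our lower bounds use Defender's forcing [11] to simulate lossy counter machines backwards.

## 2. Preliminaries

A BPP Δ has a set V of d ≥ 1 variables and finitely many rules $X\xrightarrow{a}\gamma$, where X ∈ V, γ ∈ ℕ^V and a is an action. The action τ is *silent*.

A *process* is a multiset x ∈ ℕ^V. Its elements are called *tokens*, and |x| is their number. A rule $X\xrightarrow{a}\gamma$ induces the steps $X+z\xrightarrow{a}\gamma+z$. The BPP is *normed* if every variable can reach the empty process 0.

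For U ⊆ V, we write ℕ^U for the set of processes with support in U, and $\mathbf 1_U$ for the sum of the variables in U. Fix m ≥ 2 such that |γ| ≤ m for all rules.

Write ⇒ for the reflexive transitive closure of $\xrightarrow{\tau}$. Write $x\xrightarrow{(a)}y$ if either $x\xrightarrow{a}y$, or a = τ and x = y. Tokens evolve independently, so we can speak of the descendants of a token in a run. Any run restricts to a run from any part of its initial process.

Let R be a relation on processes. Given a pair (x,y) and a step $x\xrightarrow{a}x'$, an *R-response* is a run
$$y\Rightarrow y_1\xrightarrow{(a)}y'\qquad\text{with } x\,R\,y_1 \text{ and } x'\,R\,y'.$$
A symmetric relation R is a *branching bisimulation* if, for every (x,y) ∈ R, every step of x has an R-response. The largest such relation is *branching bisimilarity*, written ≈. This is the usual "semi-branching" presentation of that equivalence [1, 7].

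*Weak bisimilarity* $\approx_w$ is defined in the same way, with responses $y\Rightarrow\xrightarrow{(a)}\Rightarrow y'$ subject only to x′ R y′.

Both relations are *congruences*, meaning equivalences compatible with addition, and ≈ is contained in $\approx_w$. By induction on the run, if x ≈ y and $x\Rightarrow x_1\xrightarrow{(a)}x'$, then $y\Rightarrow y_1\xrightarrow{(a)}y'$ with y₁ ≈ x₁ and y′ ≈ x′.

Write x ≽ y if x ⇒ y′ ≈ y for some y′. This is a preorder that is compatible with addition and contains both ≈ and ⇒. Moreover,
$$x\succeq y\succeq x\quad\text{implies}\quad x\approx y. \tag{1}$$
Indeed, the relation "x ≽ y ≽ x" is a branching bisimulation: y first moves silently to a process equivalent to x, and then responds.

We say that z *divides* y if y ≈ z + z′ for some z′.

Put $c=2dm^{d+1}$. The first lemma is a standard pruning argument.

**Lemma 1 (pruning).** If x ⇒ z and z₀ ≤ z, then there is z′ with z₀ ≤ z′ ≤ z such that x ⇒ z′ in at most c(|x| + |z₀|) steps.

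*Proof.* Represent silent runs from x by derivation forests whose roots are the tokens of x. Each node is either final, or is expanded by a silent rule, possibly with no children. The result of the run is the multiset of final nodes.

Among forests whose result z′ satisfies z₀ ≤ z′ ≤ z, take one with the fewest nodes. Mark final nodes forming z₀. For a node ν, let μ(ν) be the set of marked nodes in its subtree. No node has a proper descendant with the same variable and the same μ, since replacing the upper subtree by the lower one would contradict minimality.

Any two sets μ(ν) are nested or disjoint, so at most 2|z₀| distinct nonempty sets occur. Nodes with the same nonempty set lie on one branch, so there are at most d of them. Thus at most 2d|z₀| nodes have μ ≠ ∅.

The other nodes form at most |x| + 2dm|z₀| trees. Each has at most d levels, hence fewer than $m^d$ nodes. The total number of nodes is at most $m^d(|x|+2dm|z_0|)\le c(|x|+|z_0|)$. ∎

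## 3. Short responses

### 3.1 Absorbed and erasable variables

For a process x, define
$$A(x)=\{X : y(X)\text{ is unbounded over } y\approx x\},$$
$$E(x)=\{X : X\Rightarrow\delta\text{ for some }\delta\in\mathbb N^{A(x)}\}.$$
We call these variables *absorbed* and *erasable* at x. The algorithm will never need to compute these sets.

Three facts are immediate:

- A(x) ⊆ E(x).
- If z divides y, then A(z) ⊆ A(y) and E(z) ⊆ E(y).
- The processes equivalent to x have a bounded number of tokens outside A(x).

**Lemma 2.**

(a) If $x\xrightarrow{a}x'$ and X ∈ A(x), then X ⇒ δ for some $\delta\in\mathbb N^{A(x)\cap A(x')}$. In particular, A(x) ⊆ E(x′).

(b) We have x + v ≈ x if and only if $v\in\mathbb N^{A(x)}$.

(c) If x + w ≽ x, then $w\in\mathbb N^{E(x)}$.

*Proof.* (a) Take y ≈ x and a ≈-response $y\Rightarrow y_1\xrightarrow{(a)}y'$. All but at most one of the tokens of y₁ survive in y′. So the number of tokens of y₁ outside A(x) ∩ A(x′) is bounded independently of y. Choose y with y(X) above this bound. Then some copy of X in y has all its descendants in y₁ inside A(x) ∩ A(x′).

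(b) If x + v ≈ x, then x + Nv ≈ x for all N, so $v\in\mathbb N^{A(x)}$.

For the converse, write x ∼ y if x and y divide each other. Let X ∈ A(x). By Dickson's lemma there are y ≤ y′, both equivalent to x, with y(X) < y′(X). Then x + (y′ − y) ≈ x. Adding such differences, we see that every $v\in\mathbb N^{A(x)}$ lies below some u with x + u ≈ x. Hence
$$x\sim x+v\qquad\text{for all } v\in\mathbb N^{A(x)}. \tag{2}$$

It remains to show that ∼ is a branching bisimulation. Let x ∼ y and $x\xrightarrow{a}x'$. Write y ≈ x + v and x ≈ y + v′. Then x + v + v′ ≈ x, so $v\in\mathbb N^{A(x)}$. By (a), v ⇒ δ for some $\delta\in\mathbb N^{A(x)\cap A(x')}$. Thus
$$y\approx x+v\Rightarrow x+\delta\xrightarrow{a}x'+\delta .$$
So $y\Rightarrow y_1\xrightarrow{(a)}y'$ with y₁ ≈ x + δ and y′ ≈ x′ + δ. By (2), this is a ∼-response.

(c) By induction, x + Nw ≽ x for all N. So $x+Nw\Rightarrow x_N\approx x$ for some $x_N$. The number of tokens of $x_N$ outside A(x) is bounded independently of N. For N above this bound, every variable of w has a copy all of whose descendants in $x_N$ lie in A(x). ∎

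### 3.2 The truncation lemma

Given n, define numbers $k_j$ and $t_j$ for j = d, d−1, …, 0 by
$$t_{d+1}=0,\qquad k_j=c\,(n+d\,t_{j+1}),\qquad t_j=k_j(k_j+1),$$
and put f(n) = t₀. Then $t_0\ge t_1\ge\dots\ge t_{d+1}$. With K = cd(n+1), we have $t_j+1\le K^2(t_{j+1}+1)^2$, so
$$f(n)\le \big(cd(n+1)\big)^{2^{d+2}}. \tag{3}$$

The next lemma says that the class of a small process cannot depend on a very large number of erasable tokens.

**Lemma 3 (truncation).** Let x ≈ y + w with |x| ≤ n. Suppose every variable X occurring in w satisfies X ∈ E(y) and y(X) ≥ f(n). Then x ≈ y.

*Proof.* Put A = A(y) and E = E(y). The process w reduces silently to an element of ℕ^A, so x ≽ y by Lemma 2(b). By (1), it remains to prove y ≽ x.

We work modulo A. Define
$$z\unrhd z' \iff z+\alpha\succeq z'+\alpha'\ \text{ for some }\alpha,\alpha'\in\mathbb N^A.$$
This is a preorder that is compatible with addition and contains ≽. It satisfies e ⊵ 0 for all e ∈ ℕ^E, and 0 ⊵ α for all α ∈ ℕ^A.

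If y divides both z and z′, then z ⊵ z′ implies z ≽ z′, by Lemma 2(b). It therefore suffices to prove **y ⊵ x**.

We will use the following property twice.

> **(P)** If z divides y and z + e ⊵ z, then e ∈ ℕ^E.

Indeed, the hypotheses give y + e ⊵ y, hence y + e ≽ y, and Lemma 2(c) applies.

**Step 1: an extremal decomposition of y.**

Call a set U *large* if supp(w) ⊆ U ⊆ E and $t_{|U|}\mathbf 1_U$ divides y. The set supp(w) is large by hypothesis. Fix an inclusion-maximal large set U, and put j = |U|, $t=t_j$ and $k=k_j$.

For Y ∈ A we have y ≈ y + tY. So maximality of U gives A ⊆ U. Let
$$D=\{Y\in E : X\unrhd Y\text{ for some }X\in U\}.$$
Then A ⊆ U ⊆ D ⊆ E, and the following hold.

> **(D1)** If b ∈ ℕ^D, b′ ∈ ℕ^E and b ⇒ b′, then b′ ∈ ℕ^D.
>
> **(D2)** If b ∈ ℕ^D and |b| ≤ t, then $t\mathbf 1_U\unrhd b$.

For (D1), each token Y′ of b′ belongs to some γ ≤ b′ with Y ⇒ γ and Y ∈ D. Since γ ∈ ℕ^E, we get Y ⊵ γ ⊵ Y′. For (D2), use $\mathbf 1_U\unrhd 0$ and $\mathbf 1_U\unrhd Y$ for each Y ∈ D.

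Among all decompositions
$$y\approx h+v+t\mathbf 1_U,\qquad h\in\mathbb N^V,\ v\in\mathbb N^D, \tag{4}$$
fix one in which v has the greatest number of tokens outside A. Such decompositions exist because U is large. The maximum exists because processes equivalent to y have boundedly many tokens outside A. This choice gives:

> **(M)** If h′ + b ≈ h + α with b ∈ ℕ^D and α ∈ ℕ^A, then b ∈ ℕ^A and h′ ⊵ h.

Indeed, $y\approx y+\alpha\approx h'+(b+v)+t\mathbf 1_U$. Maximality forces b ∈ ℕ^A, and then h′ ⊵ h by definition.

Put $u=v+t\mathbf 1_U+w$. Then u ∈ ℕ^D and x ≈ h + u.

**Step 2: a short run from x.**

Since u ∈ ℕ^E, we have u ⇒ α for some α ∈ ℕ^A. Hence x ⇒ z for some z ≈ h + α. By (4), $y\approx z+v+t\mathbf 1_U$.

Every Y ∈ E∖U satisfies $z(Y)<t_{j+1}$, since otherwise U ∪ {Y} would be large. So the restriction z₀ of z to E∖U has size at most $d\,t_{j+1}$. Lemma 1 gives a run x ⇒ z′ of length ℓ ≤ k, where z = z′ + δ and δ vanishes on E∖U.

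Now z′ divides y, and z′ + δ + u ≈ x + α ⊵ z′. By (P), δ ∈ ℕ^E. Thus
$$z'+\delta\approx h+\alpha,\qquad \delta\in\mathbb N^U\subseteq \mathbb N^D. \tag{5}$$

**Step 3: matching the short run.**

Match the ℓ steps of x ⇒ z′ one at a time, starting from p₀ = h + u ≈ x. This gives a run
$$p_i\Rightarrow p_i'\xrightarrow{(\tau)}p_{i+1},\qquad p_i\approx p_i'\qquad(0\le i<\ell),$$
with $p_\ell\approx z'$. The equivalences $p_i\approx p_i'$ come from the branching condition.

Call the steps $p_i'\xrightarrow{(\tau)}p_{i+1}$ *distinguished*. Let s ≤ u consist of those tokens of u that have a descendant, possibly themselves, rewritten in a distinguished step. Then |s| ≤ ℓ.

Let $g_i$ and $g_i'$ be the descendants of h + s in $p_i$ and $p_i'$, respectively. Let $b_i$ be the descendants of b₀ = u − s in $p_i$. Distinguished steps do not touch the descendants of b₀. So, for i < ℓ,
$$g_i+b_i\approx g_i'+b_{i+1},\qquad h+s=g_0\Rightarrow g_i\Rightarrow g_i'\Rightarrow g_\ell. \tag{6}$$

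By (5), $g_\ell+b_\ell+\delta\approx h+\alpha$. Hence $g_\ell$ divides y, and
$$g_\ell+(b_\ell+\delta+s)\approx h+s+\alpha\unrhd g_\ell .$$
By (P), $b_\ell\in\mathbb N^E$. Since $b_0\Rightarrow b_\ell$, (D1) gives $b_\ell\in\mathbb N^D$. Now (M), applied with $h'=g_\ell$ and $b=b_\ell+\delta$, yields
$$b_\ell\in\mathbb N^A\qquad\text{and}\qquad g_\ell\unrhd h. \tag{7}$$

**Step 4: recovering u.**

By (6) and (7), for each i < ℓ,
$$h+s+b_{i+1}\ \Rightarrow\ g_i'+b_{i+1}\ \approx\ g_i+b_i\ \Rightarrow\ g_\ell+b_i\ \unrhd\ h+b_i .$$
So, in the presence of h, one copy of s turns $b_{i+1}$ back into $b_i$. Applying this for i = ℓ−1, …, 0 gives $h+\ell s+b_\ell\unrhd h+b_0$. Adding s and using $b_\ell\in\mathbb N^A$, we obtain
$$h+(\ell+1)s\ \unrhd\ h+u\ \approx\ x .$$

The process (ℓ+1)s lies in ℕ^D and has size at most k(k+1) = t. By (4), (D2) and v ⊵ 0,
$$y\ \approx\ h+v+t\mathbf 1_U\ \unrhd\ h+(\ell+1)s\ \unrhd\ x. \qquad ∎$$

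### 3.3 The response bound

Put
$$B(N)=c\,\big(N+m+d\,(f(N+m)+1)\big).$$
For fixed Δ this is a polynomial in N. By (3), it is elementary in N, d and m jointly.

**Theorem 4 (short responses).** If x ≈ y and $x\xrightarrow{a}x'$, then there is a ≈-response $y\Rightarrow y_1\xrightarrow{(a)}y'$ in which y ⇒ y₁ has at most B(|x| + |y|) steps.

*Proof.* Let n = |x| + |y| + m, so that |y| ≤ n and |x′| ≤ n. Take any ≈-response $y\Rightarrow z\xrightarrow{(a)}z'$.

If a = τ and z′ = z, then x′ ≈ z ≈ x ≈ y, and we take y₁ = y′ = y. Otherwise the last step uses a rule $X\xrightarrow{a}\gamma$.

Apply Lemma 1 to y ⇒ z with z₀(Y) = min(z(Y), f(n)+1). We obtain a run y ⇒ y₁ of at most B(|x|+|y|) steps, with z₀ ≤ y₁ ≤ z. Write z = y₁ + w. Every variable Y occurring in w satisfies y₁(Y) ≥ f(n) + 1.

Since y₁ + w ≈ y ⇒ y₁, Lemma 2(c) gives $w\in\mathbb N^{E(y_1)}$. Lemma 3, applied to y ≈ y₁ + w, gives y₁ ≈ y ≈ x. In particular y₁ + w ≈ y₁, so $w\in\mathbb N^{A(y_1)}$ by Lemma 2(b).

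The variable X occurs in z₀, hence in y₁. The same rule therefore gives $y_1\xrightarrow{a}y'$ with z′ = y′ + w. By Lemma 2(a), $w\in\mathbb N^{E(y')}$. Every Y occurring in w satisfies y′(Y) ≥ f(n). Lemma 3, applied to x′ ≈ y′ + w, gives y′ ≈ x′. ∎

## 4. Approximants and the proof of Theorem A

Let R be a finite set of pairs of processes, and let $\equiv_R$ be the least congruence containing R. Let ‖R‖ be the maximum of d, m, the length of Δ written in unary, and the sizes of the processes occurring in R.

We use three published facts.

- **(F1)** From a Petri net one can compute, in elementary time, a Presburger formula defining its mutual reachability relation (Leroux [12]).
- **(F2)** From a BPP one can compute, in elementary time, a Presburger formula defining its reachability relation [5, 21].
- **(F3)** Presburger arithmetic has elementary quantifier elimination [14]. Consequently, a satisfiable formula has a solution of size elementary in its length.

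**Lemma 5.** There is an increasing elementary function S, independent of Δ, with the following property. If $\equiv_R$ is not a branching bisimulation, then there are $x\equiv_R y$ with |x| + |y| ≤ S(‖R‖), and a step $x\xrightarrow{a}x'$ that has no $\equiv_R$-response from y.

*Proof.* The relation $\equiv_R$ is the mutual reachability relation of the Petri net with transitions R ∪ R⁻¹. This net has size elementary in ‖R‖, so (F1) gives a formula for $\equiv_R$ of elementary size. Fact (F2), applied to the silent rules, does the same for ⇒.

The pairs $x\equiv_R y$ for which some step of x has no response are therefore defined by a Presburger formula of size elementary in ‖R‖. Apply (F3). ∎

**The approximant game.** A position is a finite set R of pairs. One round is played as follows.

1. Spoiler chooses $x\equiv_R y$ with |x| + |y| ≤ S(‖R‖), and a step $x\xrightarrow{a}x'$.
2. Duplicator chooses a run $y\Rightarrow y_1\xrightarrow{(a)}y'$ in which y ⇒ y₁ has at most B(|x| + |y|) steps.
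3. The next position is R ∪ {(x,y₁), (x′,y′)}.

A player who cannot move loses. Write $x\approx_i y$ if Duplicator can avoid losing during the first i rounds from the position {(x,y)}.

Fix an increasing elementary function Γ, independent of Δ, such that ‖R′‖ ≤ Γ(‖R‖) whenever a round leads from R to R′. The game tree of depth i is finite, and by (F1) its moves can be computed. So $x\approx_i y$ is decidable in time primitive recursive in i and the input size.

A sequence z₀, z₁, … in ℕ^d is *bad* if there are no i < j with $z_i\le z_j$. Let L(d,n) be the greatest length of a bad sequence in ℕ^d with $|z_i|\le\Gamma^{i+1}(n)$ for all i. Since Γ is a fixed primitive recursive function, the length-function theorems for Dickson's lemma [6, 15] give:

- **(F4)** L(d,n) ≤ Ack(p(d+n)) for some primitive recursive p. For each fixed d, L(d,n) is bounded by a primitive recursive function of n.

**Theorem 6 (convergence).** Let n = ‖{(x,y)}‖. For every r > L(d,n),
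$$x\approx y\iff x\approx_r y.$$
In particular, ≈ is the intersection of the finite approximants.

*Proof.* Suppose x ≈ y. Duplicator maintains the invariant R ⊆ ≈. Since ≈ is a congruence, every pair that Spoiler can choose lies in ≈. Theorem 4 then supplies a permitted move that preserves the invariant.

Suppose x ≉ y. Every position R contains (x,y), so $\equiv_R$ is never a branching bisimulation. Let Spoiler always choose a pair and a step as in Lemma 5. Suppose Duplicator survives r rounds, through positions $R_0,\dots,R_r$, and write $\equiv_i$ for $\equiv_{R_i}$. By Spoiler's choice, each $R_{i+1}$ contains a pair outside $\equiv_i$.

Order processes first by size and then lexicographically. This is a well-order ≺ compatible with addition.

For each i < r, take a pair of $R_{i+1}$ outside $\equiv_i$. Its two members lie in different $\equiv_i$-classes. Take the ≺-least element of each class, and let $z_i$ be the larger of the two. Then:

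- $z_i$ is least in its $\equiv_i$-class;
- $z_i$ is not least in its $\equiv_{i+1}$-class;
- $|z_i|\le\|R_{i+1}\|\le\Gamma^{i+1}(n)$.

Suppose i < j and $z_j=z_i+u$. Choose $z\prec z_i$ with $z\equiv_{i+1}z_i$. Then $z+u\prec z_j$ and $z+u\equiv_j z_j$, contradicting the first property of $z_j$. So $z_0,\dots,z_{r-1}$ is bad, and r ≤ L(d,n). This contradicts the choice of r. ∎

**Proof of Theorem A.** Compute a number r > L(d,n) from (F4), and decide whether $x\approx_r y$. The answer is correct by Theorem 6.

The running time is primitive recursive in r and n. For fixed d it is therefore primitive recursive in n. In general it is at most Ack(p′(n)) for some primitive recursive p′, since bounds of this form are closed under applying a primitive recursive function [15]. ∎

## 5. Lower bounds

A *lossy counter machine* has finitely many states and counters, and an initial state q₀. Its instructions have the form (p, op, q), where op is inc C, dec C or zero C for a counter C. A configuration (q,v) consists of a state and a vector of counter values. A step either executes an instruction, with the usual meaning, or decreases some counters.

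Call a configuration *reachable* if it is reachable from (q₀,0). We use two published facts.

- **(L1)** Deciding whether a given configuration is reachable is ACKERMANN-hard (Urquhart [20], Schnoebelen [16]; see also [15]).
- **(L2)** It is undecidable whether the set of reachable configurations is finite (Mayr [13]).

### 5.1 Conflict nets

A *conflict net* has a finite set P of variables, finitely many unlabelled rules Y → γ with Y ∈ P and γ ∈ ℕ^P, and a symmetric *conflict* relation # on P. A variable may conflict with itself.

A process x ∈ ℕ^P is *legal* if there are no Y # Z with Y + Z ≤ x. We require:

> **(C)** For every rule Y → γ, the process Y + γ is legal.

A process is *emptiable* if it has a run to 0 in which every process, including the first, is legal.

**Lemma 7.** From a lossy counter machine one can construct in polynomial time a conflict net with the following properties. Its variables include the states and the counters. For every configuration (q,v), the process q + v is legal, and it is emptiable if and only if (q,v) is reachable.

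*Proof.* The *data variables* are C and C′ for each counter C, together with two further variables G and H. Their rules are
$$C\to C',\qquad C'\to G,\qquad G\to H,\qquad H\to 0.$$

The *control variables* are the states, a variable end, and the variables $M_\iota$ and $N_\iota$ below. Their rules are q₀ → end and end → 0, together with the following rules for each instruction ι.

| Instruction ι | Rules |
|---|---|
| (p, dec C, q) | q → p + C |
| (p, zero C, q) | $q\to M_\iota$, $\;M_\iota\to p$ |
| (p, inc C, q) | $q\to M_\iota$, $\;M_\iota\to N_\iota$, $\;N_\iota\to p$ |

Each control variable *allows* certain data variables. In the next table, "counters" means the unprimed variables.

| Control variable | Allowed data variables |
|---|---|
| a state | all counters |
| $M_\iota$, for a zero test on C | all counters except C |
| $M_\iota$, for an increment of C | all counters, C′, G |
| $N_\iota$ | all counters, G, H |
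| end | none |

A control variable conflicts with every data variable that it does not allow. The only other conflict is G # G. Condition (C) holds by inspection, and every q + v is legal.

Consider a legal run from q + v. It can enter end only if q = q₀ and v = 0. Otherwise, up to the next occurrence of a state, it performs one of the following *macro steps*:

- for (p, dec C, q), it goes to p + v + C;
- for (p, zero C, q), it goes to p + v, provided v(C) = 0;
- for (p, inc C, q), it goes to p + v, or to p + v − C if v(C) > 0.

All these macro steps can be realised. To see that there are no others, note first that data rules can fire only while an increment is being simulated. Under $M_\iota$, only C → C′ and C′ → G can fire. Passing to $N_\iota$ requires that no C′ remains, and there is at most one G. So at most one C has been removed. Under $N_\iota$, only G → H and H → 0 can fire. Passing to p requires that no G or H remains.

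If a macro step leads from q + v to p + u, then the machine can go from (p,u) to (q,v), using a loss if necessary. So emptiability implies reachability.

Conversely, suppose a macro step leads from q + v to p + u, and let v′ ≤ v. Then some macro step leads from q + v′ to p + u′ with u′ ≤ u. By induction, emptiability is preserved by losses. It is also preserved by executing an instruction, since a macro step undoes that instruction. As q₀ is emptiable, reachability implies emptiability. ∎

Both reductions below add a variable I with the rules
$$I\xrightarrow{\tau}0,\qquad I\xrightarrow{o}I.$$
One checks directly that 2I ≈ I. Hence
$$z+I\approx z\quad\text{whenever } z \text{ contains } I. \tag{8}$$

The reductions compare x + I with x. Spoiler tries to empty x, which exposes the action o of I. If he violates a conflict, Duplicator can produce a copy of I of her own.

### 5.2 Branching bisimilarity

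Given a conflict net, define a BPP $\Delta_b$ whose variables are those of P, the variable I, and a variable $W_Y$ for each Y ∈ P. Besides the rules of I, it has the following rules for each Y ∈ P:
$$Y\xrightarrow{o}Y,\qquad Y\xrightarrow{e}I,\qquad Y\xrightarrow{\tau}Y+W_Y,\qquad W_Y\xrightarrow{\tau}0,\qquad W_Y\xrightarrow{w_Y}W_Y .$$
Each net rule r = (Y → γ) gets its own visible action r, and the rules
$$Y\xrightarrow{r}\gamma,\qquad\qquad Y\xrightarrow{r}\gamma+I+W_Z\quad\text{for each } Z \mathrel{\#} Y .$$
This BPP is normed. By (1), $Z+W_Z\approx Z$ for all Z ∈ P.

**Lemma 8.** For x ∈ ℕ^P, we have x + I ≈ x in $\Delta_b$ if and only if x is not emptiable.

*Proof.* Let w and w′ range over multisets of the variables $W_Y$.

*If x is not emptiable.* Put
$$R=\{(x+w+I,\ x+w) : x\in\mathbb N^P \text{ is not emptiable}\}.$$
We show that R ∪ R⁻¹ ∪ ≈ is a branching bisimulation. A step of x + w is answered by silently deleting I and then copying the step. The steps of x + w + I are answered as follows.

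- The step $I\xrightarrow{\tau}0$ is answered by staying put.
- The step $I\xrightarrow{o}I$ is answered by some $Y\xrightarrow{o}Y$. This is possible because x ≠ 0.
- A step of a P-token that produces I is copied. The results are equivalent by (8).
- A step of x + w that changes at most the W-tokens is copied. The results are related by R.
- The remaining steps use a rule $Y\xrightarrow{r}\gamma$. Put x′ = x − Y + γ. If x′ is not emptiable, copy the step. If x′ is emptiable, then x must be illegal, while x − Y ≤ x′ is legal. So some Z in x − Y conflicts with Y. Answer with
$$x+w\xrightarrow{r}x'+w+I+W_Z .$$
This process is equivalent to x′ + w + I, because Z occurs in x′.

*If x is emptiable.* We show x + I ≉ x + w for all w, by induction on the length of an emptying run. If x = 0, then I can perform o, whereas w never can.

Otherwise, let the run begin with x → x′ by the rule r = (Y → γ). Consider the step $x+I\xrightarrow{r}x'+I$. Silent steps from x + w change only W-tokens. So a response ends either in x′ + w′, or in $x'+w'+I+W_Z$ for some Z # Y.

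The first process is not equivalent to x′ + I, by induction. The second can perform $w_Z$. But Z does not occur in x − Y, because x is legal, and it does not occur in γ, by (C). So x′ + I cannot perform $w_Z$, even after silent steps. Hence there is no ≈-response. ∎

### 5.3 Weak bisimilarity

A weak response could erase $W_Z$ after the visible step, so we need a different construction.

The BPP $\Delta_w$ has variables P ∪ {I}. Besides the rules of I, it has the following rules for each Y ∈ P:
$$Y\xrightarrow{o}Y,\qquad Y\xrightarrow{\tau}I,\qquad Y\xrightarrow{e_Y}I .$$
For each net rule r = (Y → γ), it has the rule $Y\xrightarrow{r}\gamma$, and also
$$Z\xrightarrow{r}Z+\gamma+I\qquad\text{for each } Z \text{ that conflicts with a variable of }\gamma .$$
This BPP is normed.

**Lemma 9.** For legal x ∈ ℕ^P, we have $x+I\approx_w x$ in $\Delta_w$ if and only if x is not emptiable.

*Proof.* *If x is not emptiable.* Put
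$$R=\{(x+I,\ x): x\in\mathbb N^P\text{ is legal and not emptiable}\}.$$
We show that $R\cup R^{-1}\cup{\approx_w}$ is a weak bisimulation. Steps of x, steps of I, o-loops and steps that produce I are answered as in Lemma 8.

It remains to answer $x+I\xrightarrow{r}x'+I$, where x′ = x − Y + γ. If x′ is legal, then it is not emptiable, and we copy the step. Otherwise, since x − Y and γ are both legal, some Z in x − Y conflicts with a variable of γ. Answer with
$$x\xrightarrow{r}x+\gamma+I\xrightarrow{\tau}x'+2I\approx x'+I,$$
where the second step uses $Y\xrightarrow{\tau}I$.

*If x is emptiable.* For any process z and any Z ∈ P, the number z(Z) is the greatest number of actions $e_Z$ that z can perform with only silent steps interleaved. So weakly bisimilar processes have the same P-tokens.

We use induction on the length of an emptying run. The case x = 0 is as in Lemma 8. Otherwise, let the run begin with x → x′ by r = (Y → γ). No token of x conflicts with a variable of γ, because x′ and Y + γ are legal.

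Silent steps never create P-tokens. So any weak response from x to $x+I\xrightarrow{r}x'+I$ must use the rule $Y\xrightarrow{r}\gamma$. If the response contains a silent step, then the first such step destroys a P-token, and the result has fewer P-tokens than x′ + I. If it contains none, then it ends in x′, and $x'+I\not\approx_w x'$ by induction. In both cases the response fails. ∎

### 5.4 Proofs of Theorems B and C

By Lemmas 7–9, for every configuration (q,v) of a lossy counter machine, the following are equivalent:

- (q,v) is reachable;
- q + v + I ≉ q + v in $\Delta_b$;
- $q+v+I\not\approx_w q+v$ in $\Delta_w$.

Both systems are normed and can be constructed in polynomial time. Since ACKERMANN is closed under complement, (L1) gives both hardness statements. Together with Theorem A, this proves Theorem B.

A Presburger formula for either equivalence would effectively yield, for each state q, a formula for the set {v : (q,v) is reachable}. Finiteness of a Presburger-definable set is decidable. An algorithm computing such formulas would therefore contradict (L2). This proves Theorem C. ∎

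**Remark.** All silent runs of $\Delta_w$ are finite, so it has no generators in the sense of [8]. The lower bound for weak bisimilarity therefore holds within the class of normed BPP with pure generators, for which that problem is known to be decidable [8, 18].
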